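\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{model}[theorem]{Model}
\newtheorem{algorithm}[theorem]{Algorithm}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\VC}{VC}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\Ball}{Ball}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\spn}{sp}
\DeclareMathOperator{\layer}{layer}
\DeclareMathOperator{\gap}{gap}
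\DeclareMathOperator{\pen}{pen}
\DeclareMathOperator{\score}{score}
\DeclareMathOperator{\load}{load}
\DeclareMathOperator{\dist}{dist}

\title{Private learning below the Occam bound\\ for classes of bounded VC dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every finite hypothesis class $H$ can be learned with differential privacy from $O(\log|H|)$ examples. Far fewer examples suffice at VC dimension one. Already at VC dimension two, however, no better bound in terms of $|H|$ was known, while the best lower bound is $\Omega(\log\log\log|H|)$.

We show that the logarithmic bound is never tight for classes of bounded VC dimension. Every such class has a proper, agnostic, $(\eps,\delta)$-differentially private learner that uses $(\log|H|)^{4/5+o(1)}$ examples. In general, the bound carries a factor polynomial in the VC dimension and the dual VC dimension.

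The learner solves an entropy-regularized program over short tuples of examples. Its privacy comes from the stability of the minimizer when both the objective and the feasible region depend on the data.
\end{abstract}

\section{Introduction}

How many examples are needed to find a good classifier in a class $H$? Without privacy, the answer is proportional to the VC dimension of $H$. With differential privacy \cite{DMNS06}, the basic guarantee is the private Occam's razor of Kasiviswanathan, Lee, Nissim, Raskhodnikova and Smith \cite{KLNRS11}: the exponential mechanism learns any finite class from $O(\log|H|)$ examples. A recent open problem of Nissim et al.\ \cite{N26} asks how far the private sample complexity can exceed the VC dimension. For finite classes, the most pessimistic answer would be that Occam's razor cannot be improved at all.

\begin{quote}
\emph{Are there classes of bounded VC dimension that require $\Omega(\log|H|)$ examples under $(\eps,\delta)$-differential privacy?}
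\end{quote}

For $\delta=0$ the answer is yes, and thresholds are an example \cite{FX15}. In this paper we show that under approximate differential privacy the answer is no.

\paragraph{Known bounds.}
Much better learners exist for particular classes. For thresholds, the sample complexity is governed by $\log^*|H|$ \cite{BNSV15,ALMM19,CLNSS23}. A similar dependence is achievable for halfspaces over a grid \cite{NTY25} and for all classes of VC dimension one \cite{NTY25,Yan25}. These algorithms rely on an order, a coordinate system or a tree.

For general classes, the known bounds are in terms of the Littlestone dimension $d$. After a sequence of improvements \cite{BLM20,GGKM21,Lyu25}, Moran and Yan \cite{MY26} obtained $O(d\log d)$. This does not settle the question, because $d$ can be $\Theta(\log|H|)$ at constant VC dimension.

On the other side, Stemmer and Tsfadia \cite{ST26} recently refuted the conjecture that a log-star dependence is always achievable (see also \cite{DS26}). In particular, they found classes of VC dimension two that require $\Omega(\log\log\log|H|)$ examples.

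\paragraph{From stable optimization to privacy.}
Our privacy analysis is in the spirit of a principle that Chen, Cohen-Addad, d'Orsi, Epasto, Imola, Steurer and Tiegel \cite{CCD23} developed for block models and Gaussian mixtures. Take a strongly convex program that is feasible on every dataset. Suppose its solutions can be cheaply repaired so that they become feasible for an adjacent dataset as well. Then the minimizer is stable, and a little noise hides its movement. We prove a similar stability property directly for a program whose variables are indexed by tuples of examples.

\begin{model}[Agnostic learning]\label{model}
Let $H\subseteq\{0,1\}^X$. A proper $(\alpha,\beta)$-learner receives $n$ independent examples from an arbitrary distribution on $X\times\{0,1\}$. It outputs $h\in H$ whose error, with probability at least $1-\beta$, exceeds that of the best member of $H$ by at most $\alpha$.
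\end{model}

The \emph{dual VC dimension} $\VC^*(H)$ is the VC dimension of the functions $h\mapsto h(x)$, $x\in X$. It satisfies $\VC^*(H)<2^{\VC(H)+1}$ \cite{Ass83}.

\subsection{Results}

\begin{theorem}[Private learning below the Occam bound]\label{thm:main}
There is an absolute constant $C$, and for every $\kappa>0$ a constant $C_\kappa$, such that the following holds. Let $H$ be a finite class with $|H|\ge2$, let $D=\max\{\VC(H),\VC^*(H)\}$, and let $\alpha,\beta,\eps,\delta\in(0,1/2]$. Then $H$ has an $(\eps,\delta)$-differentially private proper $(\alpha,\beta)$-learner with sample size at most
\[
 C_\kappa\left(\frac{D\log(1/(\beta\delta))}{\alpha\eps}\right)^{C}(\log|H|)^{4/5+\kappa}.
\]
\end{theorem}

\begin{corollary}\label{cor:main}
Fix $\alpha,\beta,\eps$. Consider classes with $|H|\to\infty$ and with $\VC(H)=o(\log\log|H|)$, or more generally with $D=(\log|H|)^{o(1)}$. If $\log(1/\delta)\le(\log|H|)^{o(1)}$, then $(\log|H|)^{4/5+o(1)}$ examples suffice to learn them with $(\eps,\delta)$-differential privacy.
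\end{corollary}

The corollary allows $\delta$ to be negligible in the sample size. On a finite domain, the Sauer--Shelah lemma lets us replace $\log|H|$ by $\log|X|$. To our knowledge, no $o(\log|H|)$ bound was previously known for all classes of VC dimension two, even for improper learners in the realizable case. The worst-case bounds are now as follows, suppressing the accuracy and privacy parameters.

\begin{center}
\begin{tabular}{|l|c|c|c|}
\hline
VC dimension & lower bound & previous upper bound & this paper\\
\hline
$1$ & $\Omega(\log^*|H|)$ & $\widetilde O(\log^*|H|)$ & \\
any constant $\ge2$ & $\Omega(\log\log\log|H|)$ & $O(\log|H|)$ & $(\log|H|)^{4/5+o(1)}$\\
\hline
\end{tabular}
\end{center}

We do not claim that the exponent $4/5$ is optimal, and the learner is not computationally efficient. We also leave open whether $D$ can be replaced by $\VC(H)$ in Theorem~\ref{thm:main}. This matters for classes whose VC dimension grows at least as fast as $\log\log|H|$.

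\section{Techniques}

Let $L$ be a bound on $\log|H|$. We privately replace $H$ by a subclass of size at most $e^{L/2}$ that still contains a good hypothesis, and we repeat this $O(\log L)$ times. The exponential mechanism needs $n\gtrsim L$ examples because its score has range $n$ and sensitivity $1$. We construct a random score that has range $nJ$, with $J\approx n^{1/4}$, and that behaves as if its sensitivity were about $1$. The requirement then becomes $n^{5/4}\gtrsim L$. In this overview we ignore factors polynomial in $D$ and $\log n$.

\paragraph{Probes and a graded loss.}
Give every hypothesis a public random priority. A \emph{probe} consists of a few sample points, labels for them, and a priority threshold. It specifies a list of hypotheses of high priority. We would like to select, from a public collection of small sets, a set $Y$ that contains the lists of many good probes.

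Containment is a zero-one criterion, so we refine it. Using the dual VC dimension, we build a public operation that takes a few hypotheses to a set of about $e^{L/J}$ hypotheses, their \emph{closure}. The loss of $Y$ on a probe is the number of closure steps needed to reach the list from $Y$, capped at $J$. Everything reachable in $J$ steps forms a set of size at most $e^{L/2}$, which will be our output.

\paragraph{Thick families.}
If two lists contain a common small set $B$ and both lie in the closure of $B$, their losses differ by at most $1$ for every $Y$. We prove that every dataset has a \emph{thick} family of good probes. In such a family all lists share one set $B$, and each example in each probe has about $\sqrt n$ substitutes.

The proof is a local search. From the current hypotheses we move to others that random examples have difficulty telling apart from them, for as long as this makes progress. The danger is that a long search drifts to hypotheses of large error. A multiscale potential shows that it drifts very slowly (Section~\ref{sec:potential}).

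\paragraph{Privacy from stability.}
We minimize a strongly convex function over distributions on probes. The objective rewards membership in a thick family. We then draw $n$ probes from the minimizer and add up their losses.

Changing one example has two effects. Most probabilities change by a factor $1\pm n^{-1/2}$, which the randomness of the draws hides. The probes that use the changed example disappear, but each can be replaced by a substitute at a cost of $1$ in the loss. For this to suffice, no example may be used by many draws. We therefore discard overused examples first. The logarithms of the usage probabilities have small $\ell_2$-sensitivity, so Gaussian noise hides these decisions.

\paragraph{Comparison with the framework of Chen et al.}
With \cite{CCD23} we share an always-feasible strongly convex program, a repair argument for its stability, and the separate treatment of many small changes and a few large ones. Their repair sets the variables of the changed sample to zero, and their stability lemma bounds a Euclidean distance. That would not be enough here, since deleting a drawn probe can change the score by $J$. Our repair moves mass to substitutes, and for the entropy objective we prove a pointwise multiplicative bound directly (Lemma~\ref{lem:stability}).

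\paragraph{Comparison with other work.}
The search for hypotheses that few examples can isolate is in the spirit of work on teaching sets \cite{MSWY15,CCT16}. We need, in addition, that the examples are replaceable and that the search can run for many steps. Our sets $Y$ are variants of the covers used in learning with public unlabeled data \cite{BNS13,ABM19}. We also borrow exponential priorities from graph clustering \cite{MPX13}, peeling by degree from \cite{BE10}, and a dummy outcome from sparse selection \cite{GKM20}. Privacy proofs that compare unpublished intermediate objects appear in \cite{TCKMS22,CLNSS23}.

\section{Preliminaries}

Logarithms are natural unless a base is shown. Throughout, $D\ge1$ bounds both $\VC(H)$ and $\VC^*(H)$. This bound passes to subclasses. A dataset is $S=((x_1,y_1),\dots,(x_n,y_n))$, with $n\ge3$. We write $\err_S(h)$ for the \emph{number} of mistakes of $h$ on $S$, and $\opt_S=\min_{h\in H}\err_S(h)$.

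For $q\in\mathbb R^n$ and $E\subseteq[n]$, let $q(E)=\sum_{i\in E}q_i$. A distribution $q$ on $[n]$ is \emph{$b$-spread} if $q_i\le1/b$ for all $i$. Put
\[
 g\oplus h=\{i:g(x_i)\ne h(x_i)\},\qquad \Ball_q(h,\eta)=\{g\in H:q(g\oplus h)\le\eta\}.
\]
For a sequence $T$ of labeled points, the \emph{cell} $C(T)$ is the set of $h\in H$ that agree with all of them.

By the Sauer--Shelah lemma, $H$ has at most $(t+1)^D$ restrictions to any $t$ points, and $X$ induces at most $(t+1)^D$ labelings of any $t$ hypotheses. In particular, $H$ has at most $e^\ell$ restrictions to $S$, where
\[
 \ell=D\log(n+1).
\]

\subsection{Differential privacy}

Two distributions $P,P'$ are \emph{$(\eps,\delta)$-close} if $P(O)\le e^\eps P'(O)+\delta$ and $P'(O)\le e^\eps P(O)+\delta$ for all events $O$. An algorithm is $(\eps,\delta)$-differentially private if its output distributions are $(\eps,\delta)$-close on any two datasets that differ in one entry. If consecutive members of a sequence of distributions are $(\eps_j,\delta_j)$-close, then its ends are $(\sum\eps_j,\,e^{\sum\eps_j}\sum\delta_j)$-close.

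\begin{fact}[Exponential mechanism \cite{MT07}]\label{fact:em}
Let $\Phi$ be a function on a finite set $\cY$, and draw $Y$ with probability proportional to $e^{-\lambda\Phi(Y)}$. With probability at least $1-\omega$, we have $\Phi(Y)\le\min\Phi+\log(|\cY|/\omega)/\lambda$. Changing $\Phi$ by at most $t$ pointwise changes each probability by a factor of at most $e^{2\lambda t}$.
\end{fact}

\begin{fact}[Composition \cite{BS16}]\label{fact:comp}
Consider two adaptive random processes. Suppose that, given any common history, their conditional laws at step $j$ satisfy one of the following:
\begin{enumerate}
\item[(i)] they have pointwise ratio in $[e^{-\xi_j},e^{\xi_j}]$;
\item[(ii)] they are Gaussians with covariance $v^2\,\mathrm{Id}$ whose means are at distance at most $\xi_jv$.
\end{enumerate}
If $\sum_j\xi_j^2\le\xi^2$, then the processes are $(\xi^2/2+\xi\sqrt{2\log(1/\omega)},\,\omega)$-close for every $\omega\in(0,1)$.
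\end{fact}

\subsection{Random priorities}

The \emph{priorities} $r(h)$, $h\in H$, are independent exponential random variables of mean $1$. Let $H_\tau=\{h\in H:r(h)\ge\tau\}$. A member $h$ of a set $C\subseteq H$ is \emph{$s$-high in $C$} if $r(h)\ge\max_{g\in C}r(g)-s$.

\begin{fact}\label{fact:high}
For fixed $C\subseteq H$ and $s\ge0$, the probability that more than $e^{2s}$ members are $s$-high in $C$ is at most $\exp(-e^s/2)$.
\end{fact}
\begin{proof}
Let $t=\lfloor e^{2s}\rfloor$ and assume $|C|>t$. Condition on the $(t+1)$-st largest priority in $C$ and on the set of the top $t$ members. Their excesses over this priority are independent exponentials. All of them are at most $s$ with probability $(1-e^{-s})^t\le\exp(-e^s/2)$.
\end{proof}

\section{Structure of classes of bounded dimension}

This section contains the two combinatorial tools. Neither involves privacy.

\subsection{A slowly growing potential}\label{sec:potential}

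Fix $p\in[1/2,1)$, a dataset $S$ and a set of indices $A\subseteq[n]$. For $\eta\in(0,1]$ let
\[
 \Delta(\eta)=\frac{\theta_p\,\eta}{9\ell^3},
\]
where $\theta_p\in(0,1)$ is a sufficiently small constant depending only on $p$. It will be important that $\Delta(\eta)$ does not depend on the spread parameters below.

\begin{lemma}[Slow potential]\label{lem:potential}
Let $q$ be a $b$-spread distribution on $A$, let $1\le b'\le b/2$, and let $h^\circ\in H$. There are a function $P:H\to[0,\infty)$ and $b'$-spread distributions $q^h$ on $A$, one for each $h\in H$, such that
\begin{enumerate}
\item[(i)] $P(h^\circ)\le\eta$, and $P(h)\ge q(h\oplus h^\circ)$ for all $h$;
\item[(ii)] $P(g)\le P(h)+32(b'/b)^p$ for all $h$ and all $g\in\Ball_{q^h}(h,\Delta(\eta))$.
\end{enumerate}
\end{lemma}
\begin{proof}
In this proof all disagreement sets are restricted to $A$. Let $H|_A$ be the set of restrictions of $H$ to the examples in $A$.

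\emph{One scale.} For $t\ge1$ define
\[
 F_t(h)=\min_{\lambda\in[0,1/t]^A}\Bigl\{\log\sum_{f\in H|_A}e^{-\lambda(h\oplus f)}+\tfrac14\|\lambda\|_1\Bigr\}.
\]
The logarithm is nonnegative, and $\lambda=0$ is feasible. Hence $0\le F_t(h)\le\ell$, and a minimizer $\lambda$ has $\|\lambda\|_1\le4\ell$. Let $\nu(f)\propto e^{-\lambda(h\oplus f)}$. First-order optimality gives
\begin{equation}\label{eq:kkt}
 \lambda_i<1/t\quad\Longrightarrow\quad\Pr_{f\sim\nu}[i\in h\oplus f]\le\tfrac14 .
\end{equation}
Let $g\in H$ and $E=h\oplus g$. We claim that
\begin{equation}\label{eq:scale}
 F_t(g)-F_t(h)\le
 \begin{cases}
 \lambda(E)&\text{always},\\
 \lambda(E)-\frac18&\text{if $|E|\ge2t$ and $\lambda(E)\le1$}.
 \end{cases}
\end{equation}
Take $\mu\in[0,1/t]^E$, and let $\lambda'$ equal $\mu$ on $E$ and $\lambda$ elsewhere. Put $Z(f)=\mu(E\setminus(h\oplus f))$. Then $\lambda'(g\oplus f)\ge\lambda(h\oplus f)-\lambda(E)+Z(f)$, so
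\[
 F_t(g)\le F_t(h)+\lambda(E)+\log\mathbb E_\nu e^{-Z}+\tfrac14\|\mu\|_1 .
\]
The choice $\mu=0$ gives the first case. In the second case, at most $t$ indices of $E$ have $\lambda_i=1/t$. Let $\mu$ be the uniform distribution on the other indices of $E$, of which there are at least $t$. Then $Z\in[0,1]$, and $\mathbb E_\nu Z\ge3/4$ by \eqref{eq:kkt}. Since $e^{-Z}\le1-Z/2$, the logarithm is at most $-3/8$. This proves \eqref{eq:scale}.

\emph{All scales.} Let $\theta=\theta_p\eta/\ell$. If $\theta b<4b'$, take $P(h)=q(h\oplus h^\circ)$ and $q^h=q$. The increase in (ii) is then at most $\theta<4b'/b$.

Otherwise, use the scales $t_j=2^{-j}\theta b$ for all integers $j\ge0$ with $t_j\ge4b'$. There are at most $\log_2n\le2\ell$ of them, and the smallest is below $8b'$. Define
\[
 G(h)=\sum_j2^{-pj}F_{t_j}(h),\qquad P(h)=q(h\oplus h^\circ)+64\,\theta\,G(h).
\]
Since $G\le\ell/(1-2^{-p})$, property (i) holds when $\theta_p$ is small.

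Let $\lambda^j$ be a minimizer for $F_{t_j}(h)$. The vector $q+\sum_j\lambda^j$ has total mass in $[1,9\ell^2]$, and its entries are at most $1/b+2/(4b')\le1/b'$. Let $q^h$ be its normalization, which is $b'$-spread.

Suppose $E=h\oplus g$ is nonempty and $q^h(E)\le\Delta(\eta)$. Then $q(E)\le\theta$, and $\lambda^j(E)\le\theta$ for all $j$. With $\gamma=\min\{1,|E|/(\theta b)\}$, this gives
\[
 q(E)\le\theta\gamma,\qquad \lambda^j(E)\le\min\{\theta,2^j\gamma\}.
\]
Split the next sum at $2^j=\theta/\gamma$ into two geometric series. For small $\theta_p$ we get
\[
 \sum_j2^{-pj}\lambda^j(E)\le\Bigl(\frac1{1-2^{p-1}}+\frac1{1-2^{-p}}\Bigr)\theta^{1-p}\gamma^p\le\frac{\gamma^p}{64}.
\]
If $|E|<16b'$, the first case of \eqref{eq:scale} yields
\[
 P(g)-P(h)\le\theta\gamma+\theta\gamma^p\le2\theta\Bigl(\frac{16b'}{\theta b}\Bigr)^p\le32(b'/b)^p .
\]
If $|E|\ge16b'$, take the largest scale with $t_j\le|E|/2$. It satisfies $2^{-j}\ge\gamma/4$. The second case of \eqref{eq:scale} applies at this scale and lowers $G$ by a further $2^{-pj}/8\ge\gamma^p/32$. Hence $P(g)-P(h)\le\theta\gamma-\theta\gamma^p\le0$.
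\end{proof}

As a consequence, every ball contains a smaller ball whose center has nearly the top priority.

\begin{corollary}[Local maxima]\label{cor:summit}
In the setting of Lemma~\ref{lem:potential}, suppose that $32(b'/b)^p\le\sigma\le\eta$ and that all priorities lie in $[0,2L]$. Then there are $h'\in H$ with $r(h')\ge r(h^\circ)$ and a $b'$-spread distribution $q'$ on $A$ such that every $g\in\Ball_{q'}(h',\Delta(\eta))$ satisfies
\[
 g\in\Ball_q(h^\circ,3\eta)\qquad\text{and}\qquad r(g)\le r(h')+2L\sigma/\eta .
\]
\end{corollary}
\begin{proof}
Let $h'$ maximize $r(h)-2LP(h)/\eta$ subject to $r(h)\ge r(h^\circ)$, and put $q'=q^{h'}$. Comparison with $h^\circ$ gives $P(h')\le2\eta$. For $g$ in the ball, $P(g)\le P(h')+\sigma\le3\eta$, which gives the first claim. The second is trivial if $r(g)<r(h^\circ)$, and otherwise follows from the maximality of $h'$.
\end{proof}

\subsection{A closure operation}

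Given an integer $V\ge1$, a \emph{seed} is a nonempty set of at most $V$ hypotheses. A set $Y$ contains at most $|Y|^V$ seeds.

\begin{lemma}[Closure]\label{lem:closure}
Let $|H|\le e^L$ and $\rho\ge5V$. Let $\cL$ be a family of subsets of $H$, each of size at most $e^{2\rho}$, that shatters no $V+1$ hypotheses. One can assign to every seed $B$ a set $\cl(B)\supseteq B$ of size at most $e^{4\rho}$, and an integer $\layer(B)\in[0,VL/\rho]$, with the following property.

If $h\notin\cl(B)$ and $B\cup\{h\}$ lies in a member of $\cL$, then some seed $B'\subseteq B\cup\{h\}$ has $\layer(B')<\layer(B)$.
\end{lemma}
\begin{proof}
For each $F\subseteq H$, fix a member $\Lambda_F\supseteq F$ of $\cL$, or put $\Lambda_F=\emptyset$ if there is none. Let $\spn(B)=B\cup\bigcup_{F\subseteq B}\Lambda_F$, a set of size at most $2^{V+1}e^{2\rho}$. Form a directed graph on seeds, with an arc $B'\to B$ whenever $B\subseteq B'\cup\{g\}$ for some $g\in\spn(B')$. Its out-degrees are at most $d=4^{V+1}e^{2\rho}$.

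In rounds $0,1,2,\dots$, remove all seeds whose in-degree in the remaining graph is at most $de^\rho$. By Markov's inequality, at most an $e^{-\rho}$ fraction survives each round. Let $\layer(B)$ be the round in which $B$ is removed. There are at most $e^{VL}$ seeds, so $\layer(B)\le VL/\rho$.

Let $\cl(B)$ be the union of $\spn(B)$ and of all seeds $B'$ with $B'\to B$ and $\layer(B')\ge\layer(B)$. There are at most $de^\rho$ such seeds. Hence $|\cl(B)|\le2Vde^\rho\le e^{4\rho}$.

Now let $h\notin\cl(B)$, and suppose $E=B\cup\{h\}$ lies in a member of $\cL$. It suffices to find a seed $B'\subseteq E$ with $h\in B'$ and $B'\to B$, because $h\notin\cl(B)$ then forces $\layer(B')<\layer(B)$. If $|E|\le V$, take $B'=E$. Otherwise $E$ is not shattered, so some $F\subseteq E$ is not the trace on $E$ of a member of $\cL$. Thus $\Lambda_F$ contains some $g\in E\setminus F$, and so $g\in\spn(E\setminus\{g\})$. We have $g\ne h$, since $h\notin\spn(B)$. Take $B'=E\setminus\{g\}$.
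\end{proof}

\section{Private learning of finite classes}

Theorem~\ref{thm:main} will follow by iterating the next statement.

\begin{theorem}[Private halving]\label{thm:halving}
There is an absolute constant $C$, and for every $p\in[1/2,1)$ a constant $C_p$, such that the following holds. Let $L\ge\max\{1,\log|H|\}$ and $\alpha,\beta,\eps,\delta\in(0,1/2]$. Suppose that
\begin{equation}\label{eq:n}
 n\ge C_p\,Q^C L^{4/(4+p)},\qquad\text{where }Q=\frac{D\log(n/(\beta\delta))}{\alpha\eps}.
\end{equation}
Then there is an $(\eps,\delta)$-differentially private algorithm that always outputs a nonempty $H'\subseteq H$ with $\log|H'|\le L/2$. On every dataset $S$ of size $n$, with probability at least $1-\beta$, some $h\in H'$ has $\err_S(h)\le\opt_S+\alpha n$.
\end{theorem}

If $L\le\alpha\eps n/4$, the exponential mechanism on $H$ with $\Phi=\err_S$ and $\lambda=\eps/2$ already returns a suitable single hypothesis. We therefore assume $L>\alpha\eps n/4$. By \eqref{eq:n} we also have $L\le n^2$.

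\paragraph{Parameters.}
Call a quantity \emph{moderate} if it is at most $C'Q^{C''}$, where $C'$ depends only on $p$ and $C''$ is absolute. Finitely many such bounds occur below, and we choose the constants in \eqref{eq:n} after all of them. Put $\omega=\beta\delta/100$. Define the following in order, row by row, where $\Delta_j$ denotes $\Delta(\eta_j)$:
\begin{align*}
 \eta_0&=\alpha/24, & \eta_1&=\Delta_0/6, & k_1&=\lceil(\ell+2)/\Delta_1\rceil,\\
 V&=(6Dk_1)^2, & \eta_2&=1/(8k_1(V+1)), & k_2&=\lceil(\ell+\log(8V))/\Delta_2\rceil,\\
 k&=Vk_2, & N&=(2L+1)(2n)^k, & R&=\lceil\log(N+1)\rceil+1,\\
 \Gamma&=2\log(2(n+1)R/\omega), & K&=24R(k+1)/\alpha+\Gamma .
\end{align*}
The numbers $1/\eta_j$, $1/\Delta_j$, $V$, $k$, $\log N$, $R$, $\Gamma$ and $K$ are moderate. Also, $2\eta_2\le\Delta_1\le\eta_1\le\Delta_0\le\alpha$. The remaining parameters are
\begin{align*}
 \eps_0&=\frac{\eps}{200\,\Gamma\sqrt{nR}}, & c&=\Bigl\lceil\frac8{\eps_0}\Bigl(k+\log\frac{nN}{\omega\eps_0}\Bigr)\Bigr\rceil, & b_2&=2kc,\\
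 b_0&=\frac n2\Bigl(\frac{\eta_0}{4096V}\Bigr)^2, & b_1&=\sqrt{b_0b_2}, & \sigma&=32(b_2/b_0)^{p/2},\\
 m&=\Delta_0b_0/4, & a&=\lceil3\ell n/m\rceil, & s&=L/(32V),\\
 \rho&=4VL\sigma/\eta_2, & J&=\lfloor L/(16V\rho)\rfloor .
\end{align*}
Up to moderate factors, $c$ and $b_2$ equal $\sqrt n$, $b_0$ and $m$ equal $n$, $\sigma$ equals $n^{-p/4}$, and $J$ equals $n^{p/4}$. The number $a$ is moderate. So \eqref{eq:n} ensures that
\begin{equation}\label{eq:params}
 c\le m,\qquad b_2\le b_0/4,\qquad\sigma\le\eta_2/2,\qquad
 \frac{nJ}4>\frac{6400K}{\eps}\Bigl(2DaL+\log\frac1\omega\Bigr).
\end{equation}
The last inequality is the source of the exponent in \eqref{eq:n}. Since $L\ge n/(4Q)$ and $\rho\ge L/\sqrt n$, we may also assume that $n$, $L$, $s$ and $\rho$ exceed every moderate quantity with which they are compared.

\paragraph{Public objects.}
The following objects depend on $H$ and the priorities, but not on the data. Let $\cL$ consist of all sets $C(T)\cap H_\tau$ of size at most $e^{2\rho}$, where $T\in(X\times\{0,1\})^{k_1}$ and $\tau\in\mathbb R$. On any $t=V+1$ hypotheses, the number of traces of $\cL$ is at most
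\[
 \bigl(2(t+1)^D\bigr)^{k_1}(t+1)\le(t+1)^{3Dk_1}\le2^{6Dk_1\sqrt t}<2^t .
\]
Fix $\cl$ and $\layer$ as given by Lemma~\ref{lem:closure} for this family.

For $u\in X^a$, partition $H$ according to restrictions to $u$. The \emph{net} $Y(u)$ consists of the $\lfloor e^{2s}\rfloor$ members of highest priority in each part, or the whole part if it is smaller. Let $\cY$ be the set of all nets. The two Sauer--Shelah bounds give
\[
 |Y(u)|\le(a+1)^De^{2s},\qquad|\cY|\le(|H|+1)^{Da}\le e^{2DaL}.
\]
Let $\cB_0(Y)$ be the set of seeds contained in $Y$. Let $\cB_{j+1}(Y)$ be the set of seeds contained in $\cl(B)$ for some $B\in\cB_j(Y)$. These sets increase with $j$.

\begin{definition}[Probes and their losses]
Let $A\subseteq[n]$. A \emph{probe} $z$ on $A$ consists of an integer $\tau\in[0,2L]$ and a sequence of $k$ pairs from $A\times\{0,1\}$ with distinct indices. We say that $z$ \emph{uses} these indices. Replace each index $i$ by $x_i$, and cut the sequence into consecutive blocks $T_1,\dots,T_V$ of length $k_2$. The \emph{list} of $z$ is
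\[
 \Lambda(z)=H_\tau\cap\bigl(C(T_1)\cup\dots\cup C(T_V)\bigr).
\]
For $Y\in\cY$, let $\dist(Y,z)$ be the least $j\le J$ such that every seed contained in $\Lambda(z)$ belongs to $\cB_j(Y)$, or $J$ if there is no such $j$. For a dummy symbol $\bot$, put $\dist(Y,\bot)=0$.
\end{definition}

There are at most $N$ probes. The labels in a probe need not be those in $S$.

For $h\in H$, let $\gap_S(h)=\min\{|g\oplus h|:r(g)>r(h)+s\}$, with $\min\emptyset=\infty$. The \emph{penalty} of $h$ is
\[
 \pen_S(h)=\max\bigl\{0,\ 2m-\gap_S(h),\ \err_S(h)-\opt_S-\alpha n/2\bigr\}.
\]
It changes by at most $2$ when one example changes.

\begin{definition}[Bundles and scores]
A \emph{bundle} on $A$ is a nonempty set $\cT$ of probes on $A$ for which some seed $B$ satisfies
\[
 B\subseteq\Lambda(z)\subseteq\cl(B)\qquad\text{for all }z\in\cT .
\]
For $z\in\cT$ and a position $j\in[k]$, consider the members of $\cT$ that agree with $z$ except possibly in position $j$, and count the distinct indices they have in that position. The \emph{thickness} of $\cT$ is the minimum of this count over $z$ and $j$. The \emph{value} of $\cT$ is
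\[
 \min\{c,\text{thickness of }\cT\}-\max_{z\in\cT}\max_{h\in\Lambda(z)}\pen_S(h).
\]
A probe is \emph{admissible} if it lies in a bundle on $A$. In that case $\score_{S,A}(z)$ is the largest value of such a bundle. We also declare $\bot$ admissible, with score $c$. An admissible probe is \emph{thin} if its score is at most $c/2$.
\end{definition}

If $z$ and $z'$ lie in one bundle, then $B\subseteq\Lambda(z)$ and $\Lambda(z')\subseteq\cl(B)$, and vice versa. Therefore
\begin{equation}\label{eq:lipschitz}
 |\dist(Y,z)-\dist(Y,z')|\le1\qquad\text{for every }Y\in\cY .
\end{equation}

\paragraph{The convex program.}
Let $\pi_{S,A}$ minimize the strongly convex function
\[
 \sum_z\pi(z)\log\pi(z)-\eps_0\sum_z\pi(z)\score_{S,A}(z)
\]
over distributions $\pi$ on admissible elements. Because of $\bot$, the program is always feasible. Its minimizer is $\pi_{S,A}=w_{S,A}/W_{S,A}$, where
\[
 w_{S,A}(z)=e^{\eps_0\score_{S,A}(z)},\qquad W_{S,A}=\sum_zw_{S,A}(z).
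\]
Shrinking $A$ can only decrease the weights. By the choice of $c$,
\begin{equation}\label{eq:thin}
 \sum_{z\text{ thin}}w_{S,A}(z)\le Ne^{-\eps_0c/2}\,w_{S,A}(\bot)\le\frac{\omega\eps_0}n\,w_{S,A}(\bot).
\end{equation}
Let $\load_i(\pi)$ be the probability that a draw from $\pi$ uses index $i$, and let $\psi_i(\pi)=\log(\load_i(\pi)+1/n)$.

\begin{algorithm}[Private halving]\label{alg}\mbox{}\\
\textbf{Input:} Dataset $S$.\\
\textbf{Operations:} All variables $\mathbf g_i$ below are fresh independent draws from $\mathcal N(0,1/\Gamma)$.
\begin{enumerate}
\item Draw the priorities, construct the public objects, and set $A=[n]$.
\item Balancing: repeat the following at most $R$ times.
\begin{enumerate}
\item Let $A'=\{i\in A:\psi_i(\pi_{S,A})+\mathbf g_i<\log(K/n)\}$.
\item Compute $\log(W_{S,A}/W_{S,A'})+\mathbf g_0$, and then set $A\gets A'$. Leave the loop if the computed number is at most $2$.
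\end{enumerate}
\item Sampling: draw $\mathbf z_1,\dots,\mathbf z_n$ independently from $\pi_{S,A}$.
\item Selection: let $\Phi(Y)=\sum_{j=1}^n\dist(Y,\mathbf z_j)$. Draw $\mathbf Y\in\cY$ with probability proportional to $\exp(-\eps\Phi(Y)/(6400K))$.
\item Return the union $H'$ of the seeds in $\cB_J(\mathbf Y)$.
\end{enumerate}
\end{algorithm}

The output is nonempty, and it always has the required size:
\begin{equation}\label{eq:size}
 |H'|\le V|\mathbf Y|^Ve^{4\rho VJ}\le V(a+1)^{DV}e^{L/16}e^{L/4}\le e^{L/2}.
\end{equation}
Both parts of the analysis use the following property of step 2.

\begin{lemma}[Balancing]\label{lem:balance}
For every dataset and all priorities, with probability at least $1-\omega$, the final set $A$ satisfies $|A|\ge(1-\alpha/8)n$ and $\load_i(\pi_{S,A})\le e^4K/n$ for all $i$.
\end{lemma}
\begin{proof}
With probability at least $1-\omega$, all the Gaussian variables lie in $[-1,1]$. Assume this.

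A removed index has $\load_i+1/n\ge K/(en)$, and these quantities sum to at most $k+1$. So at most $Re(k+1)n/K\le\alpha n/8$ indices are removed in total.

The total weight lies in $[e^{\eps_0c},(N+1)e^{\eps_0c}]$. It falls by a factor greater than $e$ in every round that does not pass the test in (b). Hence some round passes the test, and in that round the total weight falls by a factor of at most $e^3$. An index that survives this round had load at most $eK/n$ at its start. No weight increases, so its new load is at most $e^4K/n$.
\end{proof}

\subsection{Privacy analysis}

We fix the priorities arbitrarily. Let $S$ and $S'$ agree outside index $i^*$, where $S'=S$ is allowed. We compare the program on $S'$ with the program on $S$ in which $i^*$ may not be used.

\begin{lemma}[Stability of the minimizer]\label{lem:stability}
Let $A\subseteq[n]$ and $A^\circ=A\setminus\{i^*\}$. Write $\pi=\pi_{S',A}$ and $\pi^\circ=\pi_{S,A^\circ}$. There is a randomized \emph{repair map} with the following properties, where $\tilde\pi$ denotes the image of $\pi$ under it.
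\begin{enumerate}
\item[(i)] The map fixes $\bot$ and all probes that do not use $i^*$. It sends each non-thin probe that uses $i^*$ to a probe in a common bundle with it.
\item[(ii)] $e^{-8\eps_0}\pi^\circ\le\tilde\pi\le e^{8\eps_0}\pi^\circ$ pointwise.
\item[(iii)] $|\log W_{S',A}-\log W_{S,A^\circ}|\le4\eps_0$, and $|\psi_i(\pi)-\psi_i(\pi^\circ)|\le9\eps_0$ for every $i\in A^\circ$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $w=w_{S',A}$ and $w^\circ=w_{S,A^\circ}$. A probe on $A^\circ$ has the same list under $S$ and $S'$. Thus a bundle for $(S,A^\circ)$ is a bundle for $(S',A)$, and its two values differ by at most $2$. Conversely, take a bundle for $(S',A)$ and delete the probes that use $i^*$. If anything remains, it is a bundle for $(S,A^\circ)$. Its thickness has fallen by at most $1$, and its value by at most $3$. So the support $\Omega$ of $w^\circ$ consists exactly of the elements of the support of $w$ that do not use $i^*$, and
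\[
 e^{-3\eps_0}w^\circ\le w\le e^{3\eps_0}w^\circ\qquad\text{on }\Omega .
\]

We now define the map on admissible probes $z$ that use $i^*$. If $z$ is thin, send it to $\bot$. Otherwise take a bundle that attains the score of $z$. Its thickness exceeds $c/2$. Hence it has at least $c/2-1\ge c/4$ members that differ from $z$ only in the position holding $i^*$, and that hold another index there. Send $z$ to a uniformly random such member $z'$. This gives (i).

Each such $z'$ lies in $\Omega$. It also has $w(z')\ge w(z)$, because it belongs to the bundle that attains the score of $z$. A given $z'$ can receive weight from at most $2k$ probes, one for each position and label. So it receives at most $(8k/c)w(z')\le\eps_0w(z')$. By \eqref{eq:thin}, $\bot$ receives at most $\eps_0w(\bot)$. The image $\tilde w$ of $w$ is therefore supported on $\Omega$, has total mass $W_{S',A}$, and satisfies
\[
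 w\le\tilde w\le e^{\eps_0}w\qquad\text{on }\Omega .
\]
Thus $\tilde w$ and $w^\circ$ agree pointwise up to a factor $e^{4\eps_0}$. Summing gives the first part of (iii), and normalizing gives (ii).

Finally, let $i\in A^\circ$. A non-thin probe that uses $i$ still uses it after the repair. Together with \eqref{eq:thin} and the last display, this gives
\[
 \load_i(\pi)-\eps_0/n\le\load_i(\tilde\pi)\le e^{\eps_0}\load_i(\pi).
\]
Hence $|\psi_i(\pi)-\psi_i(\tilde\pi)|\le\eps_0$. By (ii), $|\psi_i(\tilde\pi)-\psi_i(\pi^\circ)|\le8\eps_0$.
\end{proof}

\begin{lemma}[Privacy]\label{lem:privacy}
Algorithm~\ref{alg} is $(\eps,\delta)$-differentially private.
\end{lemma}
\begin{proof}
Consider three processes.
\begin{itemize}
\item $\cM(S')$ is the algorithm on $S'$.
\item $\widetilde\cM(S')$ is the same, except that each draw in step 3 is passed independently through the repair map.
\item $\cM^\circ$ is the algorithm on $S$, started from $A=[n]\setminus\{i^*\}$.
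\end{itemize}

\emph{$\cM(S')$ and $\widetilde\cM(S')$ are $(\eps/8,3\omega)$-close.} Couple the processes up to the repair. With probability at least $1-\omega$, the conclusion of Lemma~\ref{lem:balance} holds. The number of draws that use $i^*$ is then binomial with mean at most $e^4K$. By the Chernoff bound, it exceeds $400K$ with probability at most $2^{-400K}\le\omega$. By \eqref{eq:thin}, some draw is thin with probability at most $\omega$. Outside these three events, Lemma~\ref{lem:stability}(i) and \eqref{eq:lipschitz} show that the repair changes $\Phi$ by at most $400K$ pointwise. The claim follows from Fact~\ref{fact:em}.

\emph{$\widetilde\cM(S')$ and $\cM^\circ$ are $(\eps/8,\omega)$-close.} Condition on the variables $\mathbf g_{i^*}$ of all $R$ rounds, which $\cM^\circ$ does not use. Let the \emph{transcript} consist of the noisy values in step 2(a) for $i\ne i^*$, the noisy values in step 2(b), and the $n$ elements passed to step 4. Given a common history, the current sets of the two processes are determined, and they have the form $A$ and $A\setminus\{i^*\}$.

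By Lemma~\ref{lem:stability}, the means in step 2(a) differ by at most $9\eps_0\sqrt n$ in Euclidean norm. The means in step 2(b) differ by at most $8\eps_0$. The laws of each of the $n$ elements agree up to a factor $e^{8\eps_0}$. Pad the transcript with constants if the loop ends early. Then Fact~\ref{fact:comp} applies with
\[
 \xi^2=R\Gamma(81n+64)\eps_0^2+64n\eps_0^2\le\frac{209\,\eps^2}{200^2\,\Gamma}.
\]
Since $2\log(1/\omega)\le\Gamma$, the transcripts are $(\eps/8,\omega)$-close. No probe in the transcript uses $i^*$, so both processes obtain their output from the transcript by the same randomized map. Averaging over the conditioning proves the claim.

Both claims also hold for $S'=S$. So $\cM(S)$ and $\cM(S')$ are joined through $\cM^\circ$ by four comparisons, and they are $(\eps/2,\,8e^{\eps/2}\omega)$-close. This holds for all priorities, and $8e^{\eps/2}\omega\le\delta$.
\end{proof}

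\subsection{Utility analysis}

Fix $S$. There is $u^*\in\{x_1,\dots,x_n\}^a$ such that any $g,h$ with $|g\oplus h|>m$ differ on $u^*$. Indeed, a uniformly random tuple fails with probability at most $e^{2\ell}(1-m/n)^a<1$. We fix $u^*$ before drawing the priorities.

\begin{definition}[Good priorities]\label{def:good}
The priorities are \emph{good} if all of the following hold.
\begin{enumerate}
\item[(a)] They are all at most $2L$.
\item[(b)] For every $T\in(\{x_1,\dots,x_n\}\times\{0,1\})^{k_1}$, at most $e^{2\rho}$ hypotheses are $\rho$-high in $C(T)$.
\item[(c)] In each part of the partition defined by $u^*$, at most $e^{2s}$ hypotheses are $s$-high.
\end{enumerate}
\end{definition}

By Fact~\ref{fact:high}, the priorities fail to be good with probability at most
\[
 e^{-L}+(2n)^{k_1}\exp(-e^\rho/2)+e^\ell\exp(-e^s/2)\le\omega .
\]

\begin{lemma}[Probes that are not thin]\label{lem:nonthin}
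Suppose the priorities are good. If $z$ is an admissible probe that is not thin, then $\emptyset\ne\Lambda(z)\subseteq Y(u^*)$, and every $h\in\Lambda(z)$ has $\err_S(h)\le\opt_S+\alpha n$.
\end{lemma}
\begin{proof}
The list contains a seed, so it is nonempty. Every $h$ in it has $\pen_S(h)<c/2\le m\le\alpha n/2$. This gives the error bound, and also $\gap_S(h)>m$. Any $g$ that agrees with $h$ on $u^*$ has $|g\oplus h|\le m$, and hence $r(g)\le r(h)+s$. So $h$ is $s$-high in its part, and $h\in Y(u^*)$ by Definition~\ref{def:good}(c).
\end{proof}

The main step is to show that a bundle of full value exists, whichever examples are discarded.

\begin{lemma}[Existence of a thick bundle]\label{lem:exist}
Suppose the priorities are good and $|A|\ge(1-\alpha/8)n$. Then there is a bundle on $A$ of value $c$.
\end{lemma}
\begin{proof}
We construct balls at three nested levels, and then sample probes at the innermost level. All distributions below are supported on $A$.

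\emph{Step 1: a ball with zero penalty.} Let $h^*$ minimize $\err_S$. The uniform distribution on $A$ is $(n/2)$-spread, and $32(2b_0/n)^p\le\eta_0/(128V)$. Apply Corollary~\ref{cor:summit} to this distribution, with center $h^*$, tolerance $\eta_0$ and new spread $b_0$. We obtain $h_0$ and a $b_0$-spread $q_0$ such that every $g\in\Ball_{q_0}(h_0,\Delta_0)$ satisfies
\begin{equation}\label{eq:level0}
 |g\oplus h^*|\le3\eta_0n+\alpha n/8=\alpha n/4,\qquad r(g)\le r(h_0)+s/2 .
\end{equation}
Apply the corollary again, now to $q_0$ and $h_0$, with tolerance $\eta_1$ and new spread $b_1$. Here $32(b_1/b_0)^p=\sigma\le\eta_1$ and $2L\sigma/\eta_1\le\rho/2$. We obtain $h_1$ with $r(h_1)\ge r(h_0)$ and a $b_1$-spread $q_1$ such that
\begin{equation}\label{eq:level1}
 U:=\Ball_{q_1}(h_1,\Delta_1)\subseteq\Ball_{q_0}(h_0,\Delta_0/2),\qquad\max_{g\in U}r(g)\le r(h_1)+\rho/2 .
\end{equation}
Put $\tau=\lfloor r(h_1)\rfloor$. We claim that $\pen_S(h)=0$ for every $h\in U\cap H_\tau$. The error term of the penalty is nonpositive by \eqref{eq:level0}. Next, suppose $|g\oplus h|\le2m$. Then $q_0(g\oplus h)\le2m/b_0=\Delta_0/2$, so \eqref{eq:level0} applies to $g$. It gives $r(g)\le r(h_1)+s/2\le r(h)+1+s/2\le r(h)+s$. Hence $\gap_S(h)>2m$, which proves the claim.

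\emph{Step 2: small sets near $h_1$ lie in members of $\cL$.} Let $U'=\Ball_{q_1}(h_1,2\eta_2)\cap H_\tau$, a subset of $U\cap H_\tau$. We claim that every $E\subseteq U'$ with $|E|\le V+1$ lies in a member of $\cL$.

Draw $k_1$ indices independently from $q_1$, and let $T$ be the corresponding points labeled by $h_1$. A union bound over restrictions to $S$ gives
\[
 \Pr[C(T)\not\subseteq U]\le e^{\ell-\Delta_1k_1}<1/4 .
\]
Also, $\Pr[E\not\subseteq C(T)]\le(V+1)k_1\cdot2\eta_2=1/4$. So $E\subseteq C(T)\subseteq U$ for some $T$. By \eqref{eq:level1}, all priorities in $C(T)$ are at most $\tau+\rho$. Thus every member of $C(T)\cap H_\tau$ is $\rho$-high in $C(T)$. By Definition~\ref{def:good}(b), this set belongs to $\cL$.

\emph{Step 3: a seed whose neighbors lie in its closure.} Apply Lemma~\ref{lem:potential} to $q_1$ and $h_1$, with tolerance $\eta_2$ and new spread $b_2$. We obtain $P$ and $b_2$-spread distributions $q^g$. The increment in part (ii) of that lemma is $32(b_2/b_1)^p=\sigma$. Write $U_g=\Ball_{q^g}(g,\Delta_2)$. We will find a seed $B\subseteq H_\tau$ such that
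\begin{equation}\label{eq:seed}
 U_g\cap H_\tau\subseteq\cl(B)\cap U'\qquad\text{for all }g\in B .
\end{equation}

Start from $B_0=\{h_1\}$. Suppose we have seeds $B_0,\dots,B_j$ with strictly decreasing layers, where $B_j\subseteq H_\tau$ and $P\le\eta_2+j\sigma$ on $B_j$. Then $j\le VL/\rho=\eta_2/(4\sigma)$. For $g\in B_j$ and $h\in U_g\cap H_\tau$, we get
\[
 q_1(h\oplus h_1)\le P(h)\le\eta_2+(j+1)\sigma\le2\eta_2 ,
\]
so $h\in U'$. Taking $h=g$ shows that $B_j\subseteq U'$. If every such $h$ lies in $\cl(B_j)$, then $B=B_j$ satisfies \eqref{eq:seed}. Otherwise take one with $h\notin\cl(B_j)$. By Step 2 and Lemma~\ref{lem:closure}, some seed $B_{j+1}\subseteq B_j\cup\{h\}$ has a smaller layer, and it satisfies the inductive assumptions. Layers cannot decrease forever, so we eventually find $B$.

\emph{Step 4: the bundle.} List the members of $B$ as $g_1,\dots,g_V$, with repetitions if necessary. For each $v\in[V]$, fill block $v$ with $k_2$ independent indices from $q^{g_v}$, labeled by $g_v$. Call the outcome \emph{successful} if all $k$ indices are distinct and $C(T_v)\subseteq U_{g_v}$ for every $v$. The probability of success is at least
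\[
 1-k^2/b_2-Ve^{\ell-\Delta_2k_2}\ge3/4 .
\]
Together with $\tau$, a successful outcome is a probe $z$. By construction and \eqref{eq:seed}, it satisfies $B\subseteq\Lambda(z)\subseteq\cl(B)\cap U'$. By Step 1, all members of its list have penalty zero.

A \emph{line} is the set of outcomes obtained by fixing all positions but one. Start with the set of successful outcomes. While some line contains at least one but fewer than $c$ remaining outcomes, delete them. Each line is treated at most once. The positions are independent and $b_2$-spread, so a deletion removes at most a $c/b_2=1/(2k)$ fraction of the probability of its line. For each of the $k$ positions, the corresponding lines partition the space. Hence the total probability removed is at most $1/2$, and some outcomes remain.

Distinct outcomes on a line have distinct indices in the free position, since the labels are determined by the indices. The remaining probes therefore form a bundle of thickness at least $c$ with zero penalty.
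\end{proof}

\begin{lemma}[Utility]\label{lem:utility}
With probability at least $1-\beta$, the output of Algorithm~\ref{alg} contains some $h$ with $\err_S(h)\le\opt_S+\alpha n$.
\end{lemma}
\begin{proof}
Except with probability $2\omega$, the priorities are good and the conclusion of Lemma~\ref{lem:balance} holds. By Lemma~\ref{lem:exist}, some probe then has the same weight as $\bot$, so $\pi_{S,A}(\bot)\le1/2$. By Hoeffding's inequality and \eqref{eq:thin}, except with probability $e^{-n/8}+\omega\le2\omega$, at least $n/4$ draws are probes and none is thin.

In that case Lemma~\ref{lem:nonthin} gives $\Phi(Y(u^*))=0$. By Fact~\ref{fact:em} and \eqref{eq:params}, $\Phi(\mathbf Y)<nJ/4$ except with probability $\omega$. So some drawn probe $z$ has $\dist(\mathbf Y,z)<J$, which implies $\Lambda(z)\subseteq H'$. By Lemma~\ref{lem:nonthin}, this list is nonempty and its members have the required error. The total failure probability is at most $5\omega\le\beta$.
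\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:halving}]
Combine \eqref{eq:size} with Lemmas~\ref{lem:privacy} and~\ref{lem:utility}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $p\in[1/2,1)$ with $4/(4+p)\le4/5+\kappa/2$. Let $t\ge1$ be the least integer with $2^{t-1}\ge\log|H|$. Apply Theorem~\ref{thm:halving} successively with $L=2^{t-1},2^{t-2},\dots,1$. Each application uses the same dataset, the class returned by the previous one, and the parameters
\[
 \Bigl(\frac\alpha{2t},\ \frac\beta{2t},\ \frac\eps t,\ \frac\delta t\Bigr).
\]
The last class has size at most $e^{1/2}<2$, and we output its only member $h$.

By basic composition the algorithm is $(\eps,\delta)$-differentially private. With probability at least $1-\beta/2$, we have $\err_S(h)\le\opt_S+\alpha n/2$. By uniform convergence for VC classes, $O((D+\log(1/\beta))/\alpha^2)$ examples ensure, with probability at least $1-\beta/2$, that all empirical error rates in $H$ are within $\alpha/4$ of the true ones. So the algorithm is a proper $(\alpha,\beta)$-learner.

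The sample size in the theorem satisfies \eqref{eq:n} in every round, for suitable constants. The additional factors are fixed powers of $t$ and $\log n$. They are absorbed by $(\log|H|)^{\kappa/2}$ and by increasing $C$ and $C_\kappa$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
If $\VC(H)=o(\log\log|H|)$, then $D<2^{\VC(H)+1}=(\log|H|)^{o(1)}$. Apply Theorem~\ref{thm:main} with $\kappa$ tending to zero sufficiently slowly.
\end{proof}

\end{document}
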